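# Extreme boundaries of acylindrically hyperbolic groups and of higher-rank linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yang proved that an acylindrically hyperbolic group with no nontrivial finite normal subgroup has a topologically free extreme boundary. We show that it has continuum many pairwise disjoint ones. They can be chosen to be free actions on the Cantor set, and amenable if the group is exact. The construction does not need negative curvature. The same conclusions hold for PSL_d(ℤ), and for every finitely generated, torsion-free, mixed-identity-free subgroup of GL_n(ℂ).

## 1. Introduction

Throughout, G is a countable discrete group. An *extreme boundary* of G is a compact Hausdorff G-space X, with more than two points, such that for all nonempty open U, V some g ∈ G satisfies g(X∖U) ⊂ V. Such an action is minimal. An action is *topologically free* if the fixed set of each g ≠ 1 has empty interior. The group G is *mixed-identity-free* (MIF) if no nontrivial element of G∗F_n is killed by every retraction G∗F_n → G.

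### Previous results

Ozawa [Oz] proved that a group with a topologically free extreme boundary is C\*-selfless. Answering a question of his, Yang [Y] proved that every acylindrically hyperbolic group has a metrizable extreme boundary, which is topologically free if the finite radical is trivial. Basu and Flores [BF] treated commensurators of hyperbolic groups.

Rybak [R] studied the larger class of *lim-free* groups. These have a general type action on a geodesic hyperbolic space that is topologically free on the limit set. The limit set is extremely proximal, though possibly noncompact. Acylindrically hyperbolic groups with trivial finite radical are lim-free [AD, R].

These methods do not reach PSL_d(ℤ) for d ≥ 3, which has no general type action on a hyperbolic space [H]. For higher-rank groups, some consequences of having an extreme boundary have been proved by separate arguments. Selflessness is in [Oz, V]. Amrutam, Klisse and Pagliero [AKP] proved the implications

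topologically free extreme boundary ⇒ cyclic Powers property ⇒ inner C\*-selfless ⇒ MIF, (1.1)

and established the second of these properties for PSL_d(ℤ).

### New results

**Theorem A.** *Suppose that G belongs to one of the following classes.*

1. *G is lim-free; for example, G is acylindrically hyperbolic with trivial finite radical.*
2. *G ≤ PGL_d(K), d ≥ 2, is Zariski dense in PGL_d, and either G is finitely generated and K is any field, or K is a local field and G is unbounded.*
3. *G is a finitely generated Zariski-dense subgroup of a connected adjoint simple complex algebraic group, and either G is torsion-free or the type is A, D or E.*
4. *G is a finitely generated MIF subgroup of GL_n(ℂ) that is torsion-free or has connected Zariski closure.*

*Then there are subshifts X_ω ⊂ {0,1}^G, indexed by ω ∈ {0,1}^ℕ, with the following properties.*

- *(a) Each X_ω is a topologically free extreme boundary.*
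- *(b) The diagonal action on ∏_ω X_ω is minimal. In particular, the X_ω are pairwise disjoint in the sense of Furstenberg.*
- *(c) Each X_ω is a factor of an extreme boundary Z_ω that is a Cantor set on which G acts freely, and ∏_ω Z_ω is minimal. If G is exact, the Z_ω can be chosen topologically amenable.*

Class 1, applied to the quotient by the finite radical, contains Yang's theorem for countable groups. For that class, what is new is the realization by subshifts together with (b) and (c).

Classes 2 and 3 contain PSL_d(ℤ) and all torsion-free lattices in noncompact connected simple Lie groups with trivial centre. In higher rank, to my knowledge, not even one extreme boundary was known for these lattices.

Countable linear groups are exact [GHW]. So Theorem A and (1.1) give a classification.

**Corollary B.** *Let G ≤ GL_n(ℂ) be finitely generated, and either torsion-free or with connected Zariski closure. Then the four properties in (1.1) are equivalent. They hold if and only if G has a free amenable extreme boundary on the Cantor set.*

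I do not treat general linear groups that have both torsion and a disconnected Zariski closure.

### Method

We build the boundary by imposing constraints on configurations in {0,1}^G. The condition "a given pattern occurs at g or at gt" is a conjunction of clauses with two literals each. A contradiction among such clauses is a chain of implications, and such a chain spells a relation in G. Ping-pong excludes these relations. A Hausdorff measure estimate lets us repeat the ping-pong indefinitely.

Building flows by successive approximation of subshifts is in the spirit of [FTV, GTWZ].

## 2. From ping-pong partners to subshifts

Call A ⊂ G *symmetric* if 1 ∈ A = A⁻¹. For such A and t ∈ G, an *(A,t)-word* is an expression

$$a_0t^{n_1}a_1\cdots t^{n_m}a_m,\qquad m\ge0,\quad n_i\in\mathbb Z\setminus\{0\},\quad a_i\in A,\quad a_1,\dots,a_{m-1}\ne1 .$$

Let A[t] be the set of values of these words. It is symmetric and contains A. We say that t is *free from A* if no such word with m ≥ 1 has value 1.

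A *ping-pong family* is a nonempty family 𝒯 of symmetric subsets of G such that:

- **(T1)** if A ∈ 𝒯 and F is finite and symmetric, then FAF ∈ 𝒯;
- **(T2)** for each A ∈ 𝒯 there is t, free from A, with A[t] ∈ 𝒯.

**Theorem 2.1.** *If G has a ping-pong family, then conclusions (a), (b) and (c) of Theorem A hold.*

We prove (a) and (b) here, and (c) in §3. Note that G is infinite by (T2).

### Rule systems

A *literal* is a pair ℓ = (g,i) ∈ G×{0,1}. Its *position* is $\bar\ell=g$ and its negation is ℓ\* = (g,1−i). A configuration x ∈ {0,1}^G *satisfies* ℓ if x(g) = i. The group acts by h(g,i) = (hg,i) and (hx)(g) = x(h⁻¹g). For a set p of literals, [p] is the set of configurations satisfying every member of p. A set of literals is *over F* if all its positions lie in F.

A *rule system* is a G-invariant preorder ≤ on literals such that ℓ ≤ m implies m\* ≤ ℓ\*, and ℓ ≤ ℓ\* never holds. It is *supported in B* if ℓ ≤ m implies $\bar\ell^{-1}\bar m\in B$. It defines the subshift

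$$X(\le)=\{x:\text{ if $x$ satisfies $\ell$ and $\ell\le m$, then $x$ satisfies $m$}\}.$$

A set p of literals is *consistent* if there are no ℓ, m ∈ p with ℓ ≤ m\*. The next lemma is the standard satisfiability criterion for two-literal clauses, or equivalently the extension lemma for ultrafilters on a Sageev–Roller pocset.

**Lemma 2.2.** *A set p is consistent if and only if [p] meets X(≤).*

*Proof.* The "if" direction is clear. Conversely, extend p to a maximal consistent set q. If neither ℓ nor ℓ\* is in q, maximality gives m, m′ ∈ q with m ≤ ℓ\* ≤ m′\*, a contradiction. So q contains exactly one of each pair ℓ, ℓ\*, and it defines a configuration. If ℓ ∈ q and ℓ ≤ m, then m\* ∉ q, so m ∈ q. Thus the configuration lies in X(≤). ∎

**Lemma 2.3.** *Let ≤ be a rule system supported in a symmetric set B. Let F be finite and symmetric, let t be free from A = FBF, and let p be a consistent set over F. Then there is a rule system ≤′ containing ≤ such that:*

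- *≤′ is supported in A[t];*
- *≤′ agrees with ≤ on literals over F;*
- *X(≤′) ⊂ [p] ∪ tⁿ[p] for every n ≠ 0.*

*Proof.* Let ≤′ be the preorder generated by ≤ and the arrows

$$g\ell^*\to gt^nm\qquad(g\in G,\ n\ne0,\ \ell,m\in p).$$

The set of arrows is G-invariant and closed under contraposition, so ≤′ is too. A configuration that obeys the arrows and violates some ℓ ∈ p satisfies all of tⁿp. This gives the third assertion.

Consider a chain that uses k ≥ 1 arrows:

$$u\le g_1\ell_1^*\to g_1t^{n_1}m_1\le g_2\ell_2^*\to\cdots\to g_kt^{n_k}m_k\le v .$$

Put

$$a_0=\bar u^{-1}g_1,\qquad a_i=(g_it^{n_i})^{-1}g_{i+1}\quad(0<i<k),\qquad a_k=(g_kt^{n_k})^{-1}\bar v.$$

Since ≤ is supported in B, we have a₀ ∈ BF and a_k ∈ FB. For 0 < i < k we have $m_i\le a_i\ell_{i+1}^*$. Hence a_i ∈ FBF, and a_i ≠ 1 because p is consistent. Therefore

$$\bar u^{-1}\bar v=a_0t^{n_1}a_1\cdots t^{n_k}a_k\in A[t].$$

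As B ⊂ A[t], this proves the first assertion.

If u and v were both over F, then

$$(\bar ua_0)\,t^{n_1}a_1\cdots t^{n_k}\,(a_k\bar v^{-1})$$

would be an (A,t)-word with value 1. This is impossible, which proves the second assertion. In particular, ℓ ≤′ ℓ\* fails for the literals at position 1, and by invariance it fails for all literals. So ≤′ is a rule system. ∎

### Proof of (a) and (b)

We construct finite symmetric sets F₀ ⊂ F₁ ⊂ ⋯ exhausting G, sets B_n ∈ 𝒯, and rule systems ≤_σ supported in B_n for σ ∈ {0,1}ⁿ. They will satisfy the following conditions.

- **(i)** For σ ∈ {0,1}ⁿ and i ∈ {0,1}, the system ≤_{σi} contains ≤_σ and agrees with it over F_{n+1}.
- **(ii)** Suppose that for every τ ∈ {0,1}^{n+1} we are given a ≤_τ-consistent set p_τ over F_{n+1}. Then there is a single t ∈ G with X(≤_τ) ⊂ [p_τ] ∪ t^j[p_τ] for all τ and all j ≠ 0.
- **(iii)** Let σ ∈ {0,1}ⁿ, let p be ≤_σ-consistent over F_n, and let f ∈ F_n∖{1}. Then for some h, the set p ∪ {(h,0),(fh,1)} is ≤_σ-consistent and is over F_{n+1}.

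Start with F₀ = {1}, any B₀ ∈ 𝒯, and the equality relation.

Given stage n, choose h free from F_nB_nF_n. Let F_{n+1} contain F_n, F_nh and the n-th element of an enumeration of G. An inconsistency in (iii) would give one of the equations

$$g^{-1}hb^{-1}=1,\qquad (g^{-1}f)hb^{-1}=1,\qquad h^{-1}fhb^{-1}=1$$

with g ∈ F_n and b ∈ B_n. The choice of h excludes all three. So (iii) holds.

Now make two copies of each ≤_σ, indexed by σ0 and σ1. There are finitely many tuples (p_τ) of consistent sets over F = F_{n+1}, and we treat them one at a time. Suppose the current systems are supported in B ∈ 𝒯. Choose t by (T2) for FBF, and apply Lemma 2.3 to every system with this t and its own p_τ. The new systems are supported in (FBF)[t] ∈ 𝒯. The consistent sets over F do not change. The subshifts only shrink, so inclusions obtained earlier persist. After the last tuple, (i) and (ii) hold.

Put $X_\omega=\bigcap_nX(\le_{\omega|n})$. By (i), Lemma 2.2 and compactness, for p over F_{n+1} the set [p] meets X_ω if and only if p is ≤_{ω|n}-consistent.

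If x(h) = 0 and x(fh) = 1, then fx ≠ x. So (iii) shows that X_ω is topologically free, and hence infinite.

Condition (ii), for large n, gives the following property.

> **(★)** For distinct ω₁,…,ω_k and nonempty open sets U_i ⊂ X_{ω_i}, there is t ∈ G such that X_{ω_i} = U_i ∪ t^jU_i for all i and all j ≠ 0.

With this t, a point x_i ∈ X_{ω_i} lies outside t^jU_i for at most one j ∈ ℤ. Given x₁,…,x_k, some j ∈ {0,…,k} therefore has t^{−j}x_i ∈ U_i for every i. This proves (b). In particular, each X_ω is minimal.

Finally, let U, V ⊂ X_ω be nonempty and open. Choose g with W = U ∩ g⁻¹V nonempty. By (★) there is t with t(X_ω∖W) ⊂ W. Then gt(X_ω∖U) ⊂ V, which proves (a). ∎

## 3. Free and amenable extensions

We prove (c). Fix X = X_ω and consider the Boolean algebra of its Borel sets modulo meagre sets. Let 𝔅 be any countable G-invariant subalgebra containing the clopen sets, and let Z_ω → X be its Stone space.

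Every nonzero element of 𝔅 dominates a nonempty clopen set. So every nonempty open subset of Z_ω contains the preimage of a nonempty open subset of X. Hence (★) passes to the Z_ω, and they are extreme boundaries with minimal product. Since X has no isolated points, 𝔅 is atomless and Z_ω is a Cantor set. It remains to put countably many suitable sets into 𝔅.

**Freeness.** The free part X′ of X is invariant and comeagre. For f ≠ 1, the graph on X′ joining x to fx has degree at most 2, so it has a Borel proper 3-colouring [KST]. Put the colour classes into 𝔅. Then Z_ω is partitioned into clopen sets, each disjoint from its f-translate, so f has no fixed point.

**Amenability.** Let G be exact. Fix a finite symmetric E ⊂ G and an integer N ≥ 1. We use two known facts.

- G acts amenably on βG [BO, §5.1]. So there is ξ: G → Prob(G), with finite range, such that ‖ξ(eg) − eξ(g)‖₁ ≤ 1/N for all e ∈ E and g ∈ G.
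- A locally finite Borel graph on a Polish space has asymptotic separation index at most 1 on an invariant comeagre Borel set [CJMST, Theorem 4.8]. That is, for every r this set has a Borel partition U₀ ⊔ U₁ such that, within each U_i, the equivalence relation generated by "graph distance at most r" has finite classes.

Apply the second fact to the graph on X′ joining x to ex for e ∈ E∖{1}, with r = 2N+1. Let ρ be the graph distance, and put

$$\varphi(x)=\max\{0,\,1-\rho(x,U_0)/N\}.$$

The subgraphs induced on D₀ = {φ > 0} and D₁ = {φ < 1} have finite components. Choose a base point in each component in a Borel way. For x ∈ D_i write x = gb, where b is the base point of its component in D_i, and put m_i(x) = ξ(g).

The map m = φm₀ + (1−φ)m₁ is Borel and has finite range. Since |φ(ex) − φ(x)| ≤ 1/N, it satisfies

$$\|m(ex)-e\,m(x)\|_1\le 3/N\qquad(e\in E)$$

on a comeagre set. Put its level sets into 𝔅. Then m defines a continuous map Z_ω → Prob(G) satisfying the same inequality everywhere. Doing this for all E and N makes the action amenable. This completes the proof of Theorem 2.1. ∎

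## 4. Iterating ping-pong

Let G act by bi-Lipschitz homeomorphisms on a nonempty bounded metric space Y without isolated points. Fix s > 0, and call a set *null* if its s-dimensional Hausdorff measure is zero. Write L(g,O) for the Lipschitz constant of g on O.

A set A ⊂ G is *small on* a nonempty open set O if

$$\sum_{a\in A}L(a,O)^s<\infty\qquad\text{and}\qquad \overline{Ax}\text{ is null for every }x\in O.$$

A symmetric set is *thin* if it is a finite union of sets, each small on some nonempty open set.

**Proposition 4.1.** *Suppose that for every thin A there are nonempty open sets O, P ⊂ Y, an element t ∈ G and points x₊, x₋ ∈ O such that:*

- ***(P1)** A is small on O, and aO ⊂ P for all a ∈ A∖{1};*
- ***(P2)** as n → ∞, t^{±n} → x_± uniformly on P, and L(t^{±n},P) → 0 exponentially.*

*Then the thin sets form a ping-pong family.*

*Proof.* The set {1} is thin. If A is small on O, then fAf′ is small on f′⁻¹O. This gives (T1).

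For (T2), put

$$\alpha=\sum_{a\in A}L(a,O)^s\ge1,\qquad \beta=\sum_{n\ne0}L(t^n,P)^s.$$

Replace t by a power so that α²β < 1 and tⁿP ⊂ O for all n ≠ 0.

Regard an (A,t)-word w as a string of letters a_i and t^{n_i}, omitting the last letter if m ≥ 1 and a_m = 1. Define its *domain* D(w) to be O if the string ends in a letter from A, and P otherwise. When w is applied to D(w), every letter from A is applied to points of O, and every power of t is applied to points of P. So, summing over the words with exactly m powers of t,

$$\sum_w L(w,D(w))^s\le\alpha^{m+1}\beta^m .$$

For m ≥ 1 this is less than 1, so no such word has value 1. Thus t is free from A. The bounds are also summable over m.

It remains to fix D ∈ {O,P} and x ∈ D, and to show that {wx : D(w) = D} has null closure. Fix x₀ ∈ O. The set

$$N=G\cdot\big(\overline{Ax_0}\cup\{x,x_+,x_-\}\big)$$

is null. Let z = lim w_jx lie outside N. Suppose that all the w_j begin with the same, possibly empty, string u. After passing to a subsequence, one of three cases occurs.

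1. The words have no further letter. Then z = ux ∈ N.
2. Their next letters are pairwise distinct. If these letters lie in A, then $u^{-1}z\in\overline{Ax_0}$, because diam(aO) → 0 along A. If they are powers of t, then u⁻¹z ∈ {x₊,x₋}. Again z ∈ N.
3. Their next letters are all equal.

Only the third case is possible. By induction, for every m the point z lies in $\overline{uP}$ for some initial string $u=a_0t^{n_1}\cdots a_{m-1}t^{n_m}$. The sum of diam(uP)^s over these strings is at most (αβ)^m diam(Y)^s, which tends to 0. So the set of such z is null, and A[t] is thin. ∎

## 5. Groups acting on hyperbolic spaces

Let G be in class 1. Fix a base point o in the δ-hyperbolic space. Write |g| for the distance from o to go, and (·|·) for the Gromov product at o. Let Y be the limit set, with a visual metric $d(x,y)\asymp e^{-\varepsilon(x|y)}$.

We use the following standard facts, which do not require properness [DSU]. The space Y has no isolated points. Fixed point pairs of loxodromic elements are dense in Y×Y. Also, Y has positive Hausdorff dimension, because G contains a rank-two free subgroup whose orbit map is a quasi-isometric embedding. Choose s > 0 below that dimension.

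The definition of the Gromov product gives

$$(gx|gy)=|g|+(x|y)-(x|g^{-1}o)-(y|g^{-1}o)+O(\delta),\tag{5.1}$$

$$(gx|go)=|g|-(x|g^{-1}o)+O(\delta).\tag{5.2}$$

In particular, G acts on Y by bi-Lipschitz maps.

Let A = ⋃A_j be thin, with A_j small on O_j. Below, C denotes constants independent of a ∈ A. Choose distinct points e_j, e_j′ ∈ O_j, and let K be the union of the closures of the sets A_je_j and A_je_j′. Then K is closed and null.

For a ∈ A_j, applying (5.1) to e_j and e_j′ gives $e^{-\varepsilon|a|}\le C\,L(a,O_j)$. Hence

$$\sum_{a\in A}e^{-s\varepsilon|a|}<\infty.$$

By hyperbolicity, one of (e_j|a⁻¹o) and (e_j′|a⁻¹o) is at most C. So (5.2) gives a point z_a ∈ K with (z_a|ao) ≥ |a| − C.

Since K ≠ Y, there is a ball O′ at positive distance from K. For x ∈ O′ and a ∈ A, the product (x|z_a) is uniformly bounded. On the other hand, (x|ao) ≤ |a|, so

$$(x|z_a)\ge\min\{(x|ao),\,|a|-C\}-O(\delta)\ge(x|ao)-C-O(\delta).$$

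Thus (x|ao) is uniformly bounded, and by symmetry of A so is (x|a⁻¹o). Now (5.1) and (5.2) give

$$L(a,O')\le Ce^{-\varepsilon|a|},\qquad d(ax,z_a)\le Ce^{-\varepsilon|a|}\quad(x\in O').$$

So A is small on O′. Moreover, for a outside a finite set E, the set aO′ is at distance at least d(O′,K)/2 from O′.

By topological freeness, some point of O′ is moved by every element of E∖{1}. For a small ball O around it and some c > 0, we have d(aO,O) > c for all a ∈ A∖{1}. So (P1) holds with P = {z : d(z,O) > c}.

Choose a loxodromic t with both fixed points x_± in O. The products (z|t^{∓n}o) are bounded uniformly over z ∈ P and n ≥ 1, and |tⁿ| grows linearly. So (5.1) and (5.2) give (P2). Proposition 4.1 and Theorem 2.1 now prove Theorem A for class 1. ∎

## 6. Projective dynamics

A representation is *strongly irreducible* if every finite-index subgroup acts irreducibly. A *cone* is a subset stable under all scalars.

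**Proposition 6.1.** *Let V be a finite-dimensional space over a local field k, with a nondegenerate symmetric bilinear form ⟨·,·⟩. Let G act on V preserving the form, strongly irreducibly and with unbounded image. Let 𝒞 ⊂ V be a closed G-invariant cone containing a nonzero vector. Suppose that for every f ∈ G∖{1} and v ∈ 𝒞∖{0} there is γ ∈ G with ⟨fγv,γv⟩ ≠ 0. Then G has a ping-pong family.*

*Proof.* **Step 1: a proximal representation.** We use the classical passage to an exterior power, keeping track of the form.

Let S be the closure in End(V) of the scalar multiples of elements of G. It is a semigroup, and it is closed under adjoints because g\* = g⁻¹. Let r be the least rank of a nonzero element of S, and let S_r be the set of elements of S of rank r. Since G is unbounded and its determinants are ±1, we have r < dim V. For π ∈ S_r the operator π\*π is a singular scalar, so π\*π = 0.

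Give ⋀^rV the induced form. For π ∈ S_r let x_π span ⋀^r(im π). Then ⋀^rπ is a nonzero multiple of $w\mapsto\langle x_{\pi^*},w\rangle x_\pi$. By minimality of r, for π, σ ∈ S_r and g ∈ G,

$$\sigma^*g\pi\ne0\iff\langle x_\sigma,gx_\pi\rangle\ne0.\tag{6.1}$$

Let W be the span of the x_π modulo the radical of the form on that span. By irreducibility and (6.1), each x_π is nonzero in W. Put

$$Y=\{[x_\pi]:\pi\in S_r\}\subset\mathbb P(W).$$

This set is compact and G-invariant, and it spans W. Its points are isotropic, so dim W ≥ 2.

*Claim. If H is a finite-index normal subgroup of G and [x],[y] ∈ Y, then the operator w ↦ ⟨y,w⟩x on W is a limit of scalar multiples of elements of H.*

Take x = x_π and y = x_σ. The operators π and σ\* are limits of multiples of elements of cosets g₁H and g₂H, respectively. Since H is irreducible on V, some γ ∈ g₁⁻¹Hg₂⁻¹ has πγσ\* ≠ 0. This operator has rank r and is a limit of multiples of elements of H. Its r-th exterior power proves the claim.

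By the claim, every such H is irreducible on W and minimal on Y. So Y is infinite and has no isolated points.

The Zariski closure of Y is irreducible. Indeed, some such H preserves each of its components, and a component that meets Y then contains Y by minimality. Finitely many translates of any nonempty open O ⊂ Y cover Y. Hence **O is Zariski dense in Y**, and in particular O spans W.

This has two consequences.

- **(Y1)** For f ≠ 1, the set {[x] ∈ Y : ⟨fx,x⟩ ≠ 0} is open and dense in Y.

It suffices to show that this set is nonempty. Let π ∈ S_r. The cone 𝒞 spans V and π𝒞 ⊂ 𝒞, so im π contains some v ∈ 𝒞∖{0}. Choose γ with ⟨fγv,γv⟩ ≠ 0. Then σ = γπ satisfies σ\*fσ ≠ 0, and (6.1) applies.

- **(Y2)** For every nonempty open O ⊂ Y there is t ∈ G such that t and t⁻¹ are proximal on W, with attracting points [x₊],[x₋] ∈ O.

Choose [x],[y] ∈ O with ⟨x,y⟩ ≠ 0. The operator of the claim then has rank one and is not nilpotent. Any t with a scalar multiple close enough to it is proximal, and so is t⁻¹ = t\*. Their attracting points are close to [x] and [y], and they lie in Y because Y is closed, invariant and spans W. Note that suitable multiples of t^{±n} converge to w ↦ ⟨x_∓,w⟩x_±.

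**Step 2: the exponent s.** Give W a Euclidean or Hermitian norm if k is archimedean, and a maximum norm otherwise. For unit vectors put

$$d([x],[y])=\|x\wedge y\|,\qquad \theta([x],[y])=|\langle x,y\rangle|.$$

The group G acts by bi-Lipschitz maps for the metric d, and θ is Lipschitz in each variable.

We use Guivarc'h's regularity theorem [BQ, Theorem 14.1]. It says that if a probability measure on GL(W) has a finite exponential moment and generates a strongly irreducible proximal semigroup, then there are C, s > 0 such that its stationary measure ν on ℙ(W) gives mass at most Cρ^s to the ρ-neighbourhood of any hyperplane.

Apply this to a fully supported measure on G with a finite exponential moment. The stationary measure is unique, so it is carried by Y. We use this s to define null sets. Then:

- **(Y3)** If K ⊂ Y is null, some x ∈ Y has θ(x,y) > 0 for all y ∈ K.

Indeed, cover K by balls with centres y_i and radii ρ_i, where Σρ_i^s is arbitrarily small. A point x that is orthogonal to a point of K satisfies θ(x,y_i) ≤ C′ρ_i for some i. So the set of such x has ν-measure zero.

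**Step 3: verification of (P1) and (P2).** For g ∈ G let ĝ be a scalar multiple of its action on W with norm 1, and put κ(g) = ‖⋀²ĝ‖. For unit vectors u, v,

$$d(g[u],g[v])\le\frac{\kappa(g)\,d([u],[v])}{\|\hat gu\|\,\|\hat gv\|}.\tag{6.2}$$

Let A = ⋃A_j be thin, with A_j small on O_j. Choose a basis of W consisting of unit vectors e_{ji} with [e_{ji}] ∈ O_j. For a ∈ A_j we have ‖âe_{ji} ∧ âe_{jl}‖ ≤ L(a,O_j). So κ(a) is at most a constant times L(a,O_j), and

$$\sum_{a\in A}\kappa(a)^s<\infty.$$

Let K be the union of the closures of the sets A_j[e_{ji}]. It is compact and null.

Let π be a limit of operators â along a sequence of distinct elements of A. Then ⋀²π = 0, so π has rank one. Pass to a subsequence lying in one A_j and evaluate on a basis vector e_{ji} outside ker π. This shows that the image of π is a point of K. Since A is symmetric, the same holds for π\*. Therefore π(w) = ⟨y,w⟩x for some [x],[y] ∈ K.

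By (Y3), there is a compact set O′ ⊂ Y with nonempty interior such that θ > 0 on O′×K. Then ⟨πu,v⟩ ≠ 0 for every limit π as above and all [u],[v] ∈ O′. By compactness, there are c > 0 and a finite set E such that

$$|\langle\hat au,v\rangle|\ge c\,\|u\|\,\|v\|\tag{6.3}$$

for all a ∈ A∖E and [u],[v] ∈ O′. Apply (Y1) to the elements of E∖{1}. After decreasing c, we get a nonempty open O ⊂ O′ on which (6.3) holds for all a ∈ A∖{1}.

By (6.3), ‖âu‖/‖u‖ is bounded below for [u] ∈ O. So (6.2) bounds L(a,O) by a constant times κ(a). The accumulation points of A[u] lie in K. Hence A is small on O. Also by (6.3), for a ≠ 1 the set aO lies in the open set

$$P=\{z\in Y:\ \inf_{y\in O}\theta(z,y)>c/2\}.$$

This is (P1).

Take t from (Y2) for this O. Then κ(t^{±n}) decays exponentially, and θ(z,[x_∓]) > c/2 for z ∈ P. The convergence noted after (Y2), together with (6.2), gives (P2). Proposition 4.1 finishes the proof. ∎

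## 7. Linear groups

**Lemma 7.1.** *Let G be finitely generated. Let it act on a finite-dimensional space V over an algebraically closed field, with dim V > 1, preserving a nondegenerate symmetric form and a nonzero Zariski-closed cone 𝒞. Suppose that the identity component of the Zariski closure of the image is irreducible on V and transitive on ℙ(𝒞). Suppose also that for every f ≠ 1 the function ⟨fv,v⟩ is not identically zero on 𝒞. Then G has a ping-pong family.*

*Proof.* The representation, the form, the cone and some nonzero point of the cone are all defined over a finitely generated domain R. The image of G is infinite.

Given any infinite subset of a finitely generated domain, there is an embedding of the domain in a local field under which the subset is unbounded [BG, Lemma 2.1]. So R embeds in a local field k over which G is unbounded.

Zariski closure commutes with field extension. Hence G is strongly irreducible over k, and the orbit of every k-point of ℙ(𝒞) is Zariski dense in ℙ(𝒞). Proposition 6.1 applies to 𝒞(k). ∎

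### Class 2

Let V be 𝔰𝔩_d modulo the scalar matrices it contains, with the trace form. The form is nondegenerate, and V is an absolutely irreducible PGL_d-module in every characteristic. Let 𝒞 be the image of the set of matrices x⊗φ with φ(x) = 0. The group PGL_d is transitive on ℙ(𝒞), and

$$\langle f\cdot(x\otimes\varphi),\,x\otimes\varphi\rangle=\varphi(fx)\,\varphi(f^{-1}x).$$

If f is not scalar, neither factor vanishes identically on the irreducible variety of pairs ([x],[φ]) with φ(x) = 0. So their product does not vanish identically either.

If G is finitely generated, Lemma 7.1 applies. If G is unbounded over a local field, the Cartan decomposition shows that it is unbounded on V, and Proposition 6.1 applies directly. ∎

### The adjoint representation

The exceptional elements that appear below, and their connection with mixed identities, go back to the "small elements" of Tomanov [T] and Gordeev [G]. We prove what we need.

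Let 𝔤 be a complex simple Lie algebra with Killing form ⟨·,·⟩. Let 𝒪 be the orbit of the long root vectors. We use these standard facts [CM]: the set 𝒪∪{0} is a closed cone, and 𝒪 lies in the closure of every nonzero nilpotent orbit. Put

$$\mathcal D=\{f\in\operatorname{Aut}(\mathfrak g):\ \langle fx,x\rangle=0\text{ for all }x\in\mathcal O\}.$$

This set is closed and invariant under conjugation.

**Lemma 7.2.** *Every f ∈ 𝒟 has finite order. If f ∈ 𝒟 is inner, then it lies in a maximal torus and α(f) = 1 for every long root α. In particular, in types A, D and E the only inner element of 𝒟 is 1.*

*Proof.* **(1)** *If f ∈ 𝒟, e ∈ 𝒪 and fe = ce, then c = 1.*

Complete e to an 𝔰𝔩₂-triple (e,h,e′). Then e′ ∈ 𝒪 and ⟨e,e′⟩ ≠ 0. Put u(z) = exp(z ad e), so that u(z)e′ = e′ + zh − z²e. Since fu(z) = u(cz)f,

$$0=\langle fu(z)e',u(z)e'\rangle=\langle fe',u((1-c)z)e'\rangle .$$

The coefficient of z² is −(1−c)²c⁻¹⟨e′,e⟩. So c = 1.

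**(2)** *If f ∈ 𝒟 commutes with a nontrivial cocharacter μ of Inn(𝔤), then f fixes some e ∈ 𝒪 of positive μ-weight.*

The element f normalizes the parabolic subgroup defined by μ. Every automorphism of a linear algebraic group preserves some Borel subgroup [S, Theorem 7.2], so f normalizes a Borel subgroup of this parabolic. That Borel subgroup contains the image of μ, and μ is dominant for it. Its highest root line is f-stable and has positive μ-weight. Now apply (1).

**(3)** *Every f ∈ 𝒟 is semisimple.*

Write the Jordan decomposition as f = q·exp(ad n), where q is semisimple and n is a nilpotent element of the reductive algebra 𝔤^q. Then q·exp(ad n′) ∈ 𝒟 for every n′ in the closure of the orbit of n under the connected centralizer of q. In particular, q ∈ 𝒟.

Suppose n ≠ 0. Then this orbit closure contains the minimal nonzero nilpotent orbit 𝒪_𝔥 of some simple ideal 𝔥 of 𝔤^q. Apply (2) to q and a nontrivial cocharacter of the connected subgroup with Lie algebra 𝔥. We get an element of 𝒪 ∩ 𝔤^q of positive weight, and it must lie in 𝔥. Taking the closure of its orbit shows that 𝒪_𝔥 ⊂ 𝒪.

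For an 𝔰𝔩₂-triple (e,h,e′) in 𝔥 with e ∈ 𝒪_𝔥, we then have e′ ∈ 𝒪 and

$$\langle q\exp(\operatorname{ad}e)e',e'\rangle=-\langle e,e'\rangle\ne0.$$

This contradicts q·exp(ad e) ∈ 𝒟.

**(4)** Suppose f has infinite order. By (3), the Zariski closure of the group it generates contains a nontrivial cocharacter, which fixes every vector that f fixes. This contradicts (2).

Finally, if f is inner, it lies in a maximal torus by (3). Apply (1) to the long root vectors of that torus. ∎

**Class 3** follows from Lemmas 7.1 and 7.2, with V = 𝔤 and 𝒞 = 𝒪∪{0}. ∎

### Class 4

A MIF group G has the following three elementary properties.

- Two nontrivial normal subgroups intersect nontrivially. Otherwise [a, xbx⁻¹] is a mixed identity, for nontrivial a and b in the two subgroups.
- No nontrivial normal subgroup is solvable. Indeed, the normal closure in G∗ℤ of any a ≠ 1 contains a nonabelian free group, into which a solvability law can be substituted.
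- A normal subgroup of finite index N is MIF. To see this, replace each variable of a mixed identity by its N-th power.

Let **H** be the identity component of the Zariski closure of G, and put G° = G ∩ **H**. The group G acts on the semisimple Lie algebra of **H**/Rad(**H**), permuting its simple ideals. The kernel of G° on this algebra is solvable, hence trivial. By the first and third properties, G° acts faithfully on some simple ideal 𝔤₁. It therefore acts faithfully on each member of the G-orbit 𝔤₁,…,𝔤_m of that ideal.

**The torsion-free case.** Let V = 𝔤₁⊗⋯⊗𝔤_m, with the product of the Killing forms. Let 𝒞 consist of the tensors x₁⊗⋯⊗x_m with x_i ∈ 𝒪_i∪{0}. If f ∈ G∖{1} sends 𝔤_i to 𝔤_{f(i)}, then

$$\langle f(x_1\otimes\cdots\otimes x_m),\,x_1\otimes\cdots\otimes x_m\rangle=\prod_i\langle fx_i,x_{f(i)}\rangle .$$

A factor with f(i) ≠ i is not identically zero, because each 𝒪_j spans 𝔤_j. If f(i) = i, then f has infinite order on 𝔤_i, because f has infinite order and a power of it lies in G°. So that factor is not identically zero, by Lemma 7.2. The variety ∏𝒪_i is irreducible, so the product is not identically zero. Lemma 7.1 applies.

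**The connected case.** Now G = G° is Zariski dense in Inn(𝔤), where 𝔤 = 𝔤₁. If G ∩ 𝒟 = {1}, apply Lemma 7.1 to V = 𝔤. So assume there is q ∈ G ∩ 𝒟 with q ≠ 1. By Lemma 7.2, the type is B_n or C_n with n ≥ 2, or F₄, or G₂.

Let V be the irreducible module whose highest weight is the highest short root. It has a nondegenerate invariant symmetric form. Let 𝒞 be the closure of the orbit of a highest weight vector. By Lemma 7.1, it suffices to show that no f ∈ G∖{1} lies in the closed conjugation-invariant set

$$\mathcal D'=\{f\in\operatorname{Inn}(\mathfrak g):\ \langle fv,v\rangle=0\text{ for all }v\in\mathcal C\}.$$

Suppose some f does. Fix a maximal torus T and a short root α, with root subgroup x_α(·). The weight spaces of ±α are lines in 𝒞, paired nontrivially by the form. By 𝔰𝔩₂-theory, x_α(1) sends a nonzero vector of weight −α to a vector with nonzero component of weight α. So h·x_α(1) ∉ 𝒟′ for all h ∈ T.

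If α(h) ≠ 1, then h is conjugate to h·x_α(1). The short roots generate the root lattice, so T ∩ 𝒟′ = {1}. The semisimple part of f lies in the closure of its conjugacy class. Hence f is unipotent, and the closure of its class contains no short root element.

The closure order on unipotent classes ([CM, §6.2], [C, §13.4]) leaves two possibilities. Each gives a mixed identity.

*Types C_n, F₄ and G₂.* Here f = exp(ad e) with e ∈ 𝒪. For g ∈ G put e₁ = ge and e₂ = qe₁. Then ⟨e₁,e₂⟩ = 0, because q ∈ 𝒟. For a long root vector e_i, the operator (ad e_i)² is a multiple of z ↦ ⟨e_i,z⟩e_i. So e₁ and e₂ generate a nilpotent Lie algebra of class at most 2. Thus G satisfies

$$[[y,\,qyq^{-1}],\,y]=1,\qquad y=xfx^{-1}.$$

This is a nontrivial mixed identity in the variable x, since y and qyq⁻¹ freely generate a free subgroup of G∗ℤ.

*Type B_n.* Here G ≤ SO_{2n+1}(ℂ) and f = 1+M with M² = 0. Since f is orthogonal and f⁻¹ = 1−M, every vector v is orthogonal to Mv. By Lemma 7.2, every conjugate of q has the form −r_v, where r_v is the reflection in a nonisotropic vector v. We have r_v(fv) = −v+Mv = −f⁻¹v, so

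$$r_vr_{fv}r_v=r_{f^{-1}v}.$$

Thus G satisfies

$$y\,f\,y\,f^{-1}\,y\,f^{-1}\,y\,f=1,\qquad y=xqx^{-1}.$$

This word is reduced in G∗ℤ, so it is a nontrivial mixed identity.

Both cases contradict the assumption that G is MIF. So G has a ping-pong family, and Theorem 2.1 completes the proof of Theorem A. ∎
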